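\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\BB}{\mathbb B}
\newcommand{\R}{\mathbb R}

\begin{document}
\title[Nodal sets by blow-up]
{A blow-up proof of the polynomial bound for nodal sets of bi-Laplace equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of Zhu's polynomial upper bound for the
measure of the common zero set of $u$ and $\triangle u$, where
$\triangle^2u=Wu$ on a compact smooth manifold and $W$ is bounded. The proof
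consists of one monotonicity formula and one blow-up argument. It applies to all
vector-valued solutions of $|\triangle U|\le K|U|$, so it also gives Logunov's
polynomial bound for Laplace eigenfunctions.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cM$ be a compact, connected, smooth Riemannian manifold without boundary,
of dimension $n\ge2$. This note concerns the zeros of weak solutions of
\begin{equation}\label{bi}
\triangle^2u=W(x)u\quad\text{in }\cM,\qquad \|W\|_{L^\infty}\le M,
\end{equation}
where $M\ge1$. The model case is that of an eigenfunction,
$\triangle\phi_\lambda+\lambda\phi_\lambda=0$, for which Yau \cite{Y} predicted
that the Hausdorff measure $\cH^{n-1}(\{\phi_\lambda=0\})$ is comparable to
$\sqrt\lambda$. Donnelly and Fefferman \cite{DF} proved this for analytic
metrics. For smooth metrics, Hardt and Simon \cite{HS} obtained the upper bound
$C\lambda^{C\sqrt\lambda}$, and Logunov \cite{Lo} reduced it to a power of
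$\lambda$. According to the recent preprint \cite{O}, this power cannot in
general be taken arbitrarily close to $\frac12$.

Logunov's method has since been carried over to other equations, for instance in
\cite{GR}, \cite{KL}, \cite{Z1} and \cite{Z2}. For \eqref{bi}, Zhu
\cite[Theorem 1]{Z1} proved the following result, which is stated there for
$n\ge3$.

\begin{theorem}\label{th1}
Let $u\not\equiv0$ solve \eqref{bi}. Then
\[
\cH^{n-1}(\{x\in\cM\mid u=\triangle u=0\})\le CM^\alpha,
\]
where $\alpha>\frac12$ depends only on $n$, and $C$ depends only on $\cM$.
\end{theorem}

The proof in \cite{Z1} has the same architecture as that in \cite{Lo}. The
frequency function is compared with a doubling index. A simplex lemma and a
hyperplane lemma lead to a multiscale count of the cubes of large index, and this
count gives a recursion for the nodal measure. A separate iteration of
Hardt--Simon type starts the recursion. Carleman estimates supply the global
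doubling inequality and the stability of the Cauchy problem. The sequel \cite{Z2}
treats the larger set $\{u=0\}$, which we do not consider, by Carleman estimates
and the same combinatorial scheme.

We prove Theorem \ref{th1} without a doubling index, Carleman estimates, cube
counting, or any previously known nodal bound. The argument is most naturally
written for the inequality
\begin{equation}\label{ineq}
|\triangle U|\le K|U|\quad\text{a.e.},\qquad K\ge1,
\end{equation}
where $U$ takes values in $\R^m$ and lies in $W^{2,p}_{\rm loc}$ for all
$p<\infty$.

\begin{theorem}\label{th2}
Let $U\not\equiv0$ satisfy \eqref{ineq} in $\cM$. Then
\[
\cH^{n-1}(\{x\in\cM\mid U=0\})\le CK^{2k+\frac12},
\]
where $k\ge4$ depends only on $n$ and $m$, and $C$ depends only on $\cM$ and $m$.
\end{theorem}

The idea is to blow up a ball that nearly maximizes the quotient
\[
\frac{\text{nodal measure}}{(\text{radius})^{n-1}\,(\text{frequency})^k},
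\]
and to let $k\to\infty$. After normalization, the unit ball has mass almost $1$,
and a smaller ball of radius $s$ has mass at most $s^{n-1}$. Regions where the
frequency drops by a fixed factor lose all their mass because of the power $k$.
The set on which the mass can concentrate turns out to be covered by balls with
$\sum s_i^{n-1}<1$, which is a contradiction. Since any sum below $1$ suffices, a
single hole in a flat disc does the work of the multiscale count. The same
contradiction handles bounded frequency, so no separate iteration is needed to
start the argument.

Several ingredients come from earlier work. The two geometric steps in
Lemma \ref{large} are limiting forms of Logunov's simplex and hyperplane lemmas,
and his recursion also uses a nearly extremal cube \cite{Lo}. Comparing with a
harmonic function and discarding its singular set, as in Lemma \ref{bounded},
goes back to \cite{HS}; see also \cite{HHL}. The frequency method is due to
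Almgren and to Garofalo and Lin \cite{GL}. We use Kukavica's solid integrals
\cite{Ku} and complete a square as in Davey \cite{Da}; see \cite{TWZ} for
bi-Laplace versions. The chain of balls in Lemma \ref{global} is the classical
one of \cite{DF}. The principle that stability for the Cauchy problem follows
from a three-ball inequality is taken from \cite{ARRV}. In our setting it takes a
few lines, because an error term in \eqref{ineq} can be absorbed by appending a
constant component to $U$. All of these ingredients are proved below in the form
needed. The only elliptic estimate that we quote is the interior $L^p$ estimate.

Section 2 contains the monotonicity formula and its consequences. Section 3
describes blow-up limits, and Section 4 proves the theorems. Constants denoted by
$C$ may change between occurrences.

\section{Frequency function and three-ball inequality}

We write $\BB_r(x)$ for geodesic balls, $B_r(x)$ for Euclidean balls, and
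$B_r=B_r(0)$. All balls are open. Call $(\cM,g)$ \emph{normalized} if its
injectivity radius exceeds $1$ and, for every $x\in\cM$,
\begin{equation}\label{norm}
\big|\nabla^2(\rho^2/2)-g\big|\le\rho^2,\qquad
|g_{ab}-\delta_{ab}|+|\partial g_{ab}|\le\frac1{2n}\qquad\text{in }\BB_1(x).
\end{equation}
Here $\rho=\dist(x,\cdot)$, and $g_{ab}$ are the coefficients of $g$ in normal
coordinates at $x$. Multiplying a smooth metric on $\cM$ by a large constant
makes it normalized, and further enlargement keeps it so. This operation
preserves \eqref{ineq} and multiplies $\cH^{n-1}$ by a constant. We therefore
assume from now on that all manifolds are normalized.

For a solution of \eqref{ineq}, put $\omega=r^2-\rho^2$ and
\[
H(x,r)=\int_{\BB_r(x)}|U|^2,\qquad
D(x,r)=\frac12\int_{\BB_r(x)}\omega|\nabla U|^2 .
\]
We omit $x$ when it is fixed.

\begin{proposition}\label{mono}
There are constants $C_0,C>0$, depending only on $n$, with the following
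property. Let $U$ satisfy \eqref{ineq} near the closure of $\BB_R(x)$, where
$R\le1$, and let $H(x,R)>0$. Then $H(x,r)>0$ for $0<r\le R$, the frequency
\[
N(x,r)=e^{C_0r^2}\Big(\frac{D(x,r)}{H(x,r)}+1+K^2r^4\Big)\ge1
\]
is nondecreasing in $r\in(0,R]$, and
\begin{equation}\label{growth}
\big|\,r\partial_r\log H(x,r)-2e^{-C_0r^2}N(x,r)\big|\le C(1+K^2r^4).
\end{equation}
\end{proposition}

\begin{proof}
Let $X=\nabla(\rho^2/2)$. Then $|X|=\rho$, $\nabla\omega=-2X$, and
$\nabla X=g+O(r^2)$ in $\BB_r$. Write $XU$ for the derivative of $U$ along $X$,
use the inner product of $L^2(\BB_r)$, and set
\[
G=\tfrac14\omega\triangle U,\qquad Y=XU-G .
\]
By \eqref{ineq}, $\|G\|^2\le K^2r^4H/16$. The divergence theorem for the fields
$|U|^2X$ and $\omega\nabla|U|^2$ gives
\begin{equation}\label{HD}
rH'=(n+O(r^2))H+2\langle U,Y+G\rangle,\qquad D=\langle U,Y-G\rangle .
\end{equation}
The field $T=|\nabla U|^2X-2\sum_i(XU^i)\nabla U^i$ satisfies
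\[
\dv T=(n-2+O(r^2))|\nabla U|^2-2XU\cdot\triangle U .
\]
Since $\omega$ vanishes on $\partial\BB_r$, we have
$\int_{\BB_r}\dv(\omega T)=0$, that is,
\[
\int_{\BB_r}\rho^2|\nabla U|^2=(n-2+O(r^2))D+2\|XU\|^2-4\langle XU,G\rangle .
\]
As $rD'=r^2\int_{\BB_r}|\nabla U|^2=2D+\int_{\BB_r}\rho^2|\nabla U|^2$, we obtain
\begin{equation}\label{Dprime}
rD'=(n+O(r^2))D+2\|Y\|^2-2\|G\|^2 .
\end{equation}

Let $(r_*,R]$ be the interval on which $H>0$, and put $I=D/H$ there. From
\eqref{HD}, \eqref{Dprime} and the Cauchy--Schwarz inequality,
\begin{align*}
rI'&=O(r^2)I+\frac2{H^2}\Big(\|Y\|^2H-\langle U,Y\rangle^2
-\|G\|^2H+\langle U,G\rangle^2\Big)\\
&\ge-C_0r^2I-\tfrac18K^2r^4
\end{align*}
for some $C_0=C_0(n)$. Hence $N'\ge0$. Moreover, \eqref{HD} gives
$rH'/H=n+2I+O(Kr^2)$, which implies \eqref{growth}. Finally, \eqref{growth} and
$N(r)\le N(R)$ show that $r\partial_r\log H$ is bounded on $(r_*,R]$. If $r_*$
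were positive, this would force $H(r_*)>0$. Thus $r_*=0$.
\end{proof}

\begin{corollary}\label{three}
There are $C>0$ and $\theta\in(0,1)$, depending only on $n$, such that
\[
\|U\|_{L^2(\BB_{2r}(x))}\le
e^{CK^2}\|U\|_{L^2(\BB_r(x))}^{\theta}\|U\|_{L^2(\BB_{4r}(x))}^{1-\theta}
\]
whenever $4r\le1$ and $U$ satisfies \eqref{ineq} near the closure of
$\BB_{4r}(x)$.
\end{corollary}

\begin{proof}
We may assume $H(4r)>0$. Integrate \eqref{growth} over $[r,2r]$ and over
$[2r,4r]$. By the monotonicity of $N$,
\begin{equation}\label{sandwich}
\log\frac{H(2r)}{H(r)}-CK^2\le(2\log2)N(2r)
\le e^{C_0}\log\frac{H(4r)}{H(2r)}+CK^2 .
\end{equation}
This gives the assertion with $\theta=(1+e^{C_0})^{-1}$.
\end{proof}

A crude global bound for the frequency is enough for our purposes.

\begin{lemma}\label{global}
Let $U\not\equiv0$ satisfy \eqref{ineq} in $\cM$. For all $x\in\cM$ and
$0<r\le\frac14$ we have $H(x,r)>0$ and $N(x,r)\le CK^2$, where $C$ depends only
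on $\cM$.
\end{lemma}

\begin{proof}
Assume $\int_\cM|U|^2=1$. Then $H(y,\frac14)\ge1/C$ at some point $y$. Whenever
$\dist(x,z)\le\frac14$, Corollary \ref{three} gives
\[
H(z,\tfrac14)\le H(x,\tfrac12)\le e^{CK^2}H(x,\tfrac14)^\theta .
\]
Every point is joined to $y$ by at most $4\diam\cM+1$ such steps. Hence
$H(x,\frac14)\ge e^{-CK^2}$ for all $x$. The second inequality in
\eqref{sandwich} now gives $N(x,\frac14)\le CK^2$, and Proposition \ref{mono}
completes the proof.
\end{proof}

\section{Blow-up limits}

Let $k\ge4$ be an integer, and let $U\not\equiv0$ satisfy \eqref{ineq} in $\cM$.
Call a ball $\BB_r(x)$ \emph{$k$-admissible} if $r\le k^{-2}K^{-1/2}$. For such a
ball put
\[
\mathcal N_k(x,r)=\sup_{y\in\BB_{2r}(x)}N(y,kr)\in[1,\infty).
\]

Fix $n$ and $m$. Suppose that for each $k$ we are given a normalized manifold
$\cM_k$, a solution $U_k\not\equiv0$ of \eqref{ineq} with constant $K_k$, and a
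$k$-admissible ball $\BB_{r_k}(x_k)$. Write $N_k=\mathcal N_k(x_k,r_k)$ and
$Z_k=\{U_k=0\}$.

Let $g_k$ be the metric of $\cM_k$ multiplied by $r_k^{-2}$. Denote its
Laplacian, distance and balls by $\triangle_k$, $d_k$ and $\BB^k_s(y)$. Normal
coordinates for $g_k$ at $x_k$ identify $\BB^k_s(x_k)$ with $B_s$ for $s\le k^2$.
By \eqref{norm}, $g_k$ tends to the Euclidean metric in $C^1_{\rm loc}(\R^n)$,
and $d_k(y,z)\to|y-z|$ locally uniformly. Admissibility gives
\begin{equation}\label{scaled}
|\triangle_kU_k|\le k^{-4}|U_k| .
\end{equation}
In this section, $L^2$ norms are taken with respect to $g_k$. The interior $L^p$
estimate \cite[Theorem 9.11]{GT} states that
$\|v\|_{W^{2,p}(\Omega')}\le C(\|\triangle_kv\|_{L^p(\Omega)}+\|v\|_{L^p(\Omega)})$
for $\Omega'\Subset\Omega\Subset\R^n$ and $1<p<\infty$, with $C$ independent of
large $k$. Applying it finitely many times, together with \eqref{scaled} and
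Sobolev embedding, we get
\begin{equation}\label{interior}
\|U_k\|_{C^{1,1/2}(\Omega')}\le C(\Omega',\Omega)\,\|U_k\|_{L^2(\Omega)} .
\end{equation}

Multiply $U_k$ by a constant so that $\|U_k\|_{L^2(B_1)}=1$. For $y\in B_2$ and
$0<s\le k$ define
\[
f_k(y,s)=\frac1{N_k}\log\|U_k\|_{L^2(\BB^k_s(y))},\qquad
\beta_k(y,s)=\frac{N(y,r_ks)}{N_k},
\]
where $N$ is the frequency of $U_k$ in the original metric. The function
$\beta_k$ is nondecreasing in $s$. The definition of $N_k$ and \eqref{growth}
give
\begin{equation}\label{slope}
0<\beta_k\le1,\qquad |s\partial_sf_k-\beta_k|\le C\big(k^{-2}+N_k^{-1}\big).
\end{equation}

The next two lemmas find a small exceptional set $E$, first when $N_k$ stays
bounded and then when $N_k\to\infty$. In both, $k$ may run through any sequence
tending to infinity.

\begin{lemma}\label{bounded}
Suppose that $N_k$ is bounded. After passing to a subsequence, there is a compact
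set $E\subset\overline{B_1}$ with $\cH^{n-1}(E)=0$ such that every point of
$\overline{B_1}\setminus E$ has a neighborhood $O$ with
$\limsup_k\cH^{n-1}(Z_k\cap O)<\infty$.
\end{lemma}

\begin{proof}
By \eqref{slope}, $\|U_k\|_{L^2(B_3)}$ is bounded. By \eqref{interior} and
\eqref{scaled}, a subsequence converges in $C^1(\overline{B_2})$ to a harmonic
map into $\R^m$ whose $L^2(B_1)$ norm is $1$. Let $h\not\equiv0$ be one of its
components, and let $h_k$ be the corresponding component of $U_k$. Put
\[
E=\{y\in\overline{B_1}\mid h(y)=0,\ \nabla h(y)=0\}.
\]
At a point of $E$, the analytic function $h$ vanishes to a finite order $d\ge2$.
So some derivative $w$ of $h$ of order $d-2$ has $\nabla w=0$ and
$\nabla^2w\ne0$ there. This Hessian is symmetric and traceless, so its rank is at
least two. Thus $E$ is covered by countably many sets
$\{\nabla w=0,\ \rank\nabla^2w\ge2\}$. Each of them is locally contained in a
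submanifold of codimension two, and hence $\cH^{n-1}(E)=0$.

Let $y\in\overline{B_1}\setminus E$. If $h(y)\ne0$, then $Z_k$ misses a fixed
neighborhood of $y$ for large $k$. Otherwise some partial derivative
$\partial_ah(y)$ is nonzero. On a small cube around $y$ we then have
$|\partial_ah_k|\ge1/C$ and $|\nabla h_k|\le C$ for large $k$. In this cube the
set $\{h_k=0\}$, which contains $Z_k$, is a graph over a subset of a face, with
Lipschitz constant at most $C^2$. Its measure is therefore bounded.
\end{proof}

Let $\sigma$ denote the $\cH^{n-1}$ measure of the unit ball of $\R^{n-1}$.

\begin{lemma}\label{large}
Suppose that $N_k\to\infty$. After passing to a subsequence, there is a compact
set $E\subset\overline{B_1}$ with the following properties.
\begin{itemize}
\item[(i)] For every point of $\overline{B_1}\setminus E$ there are a
neighborhood $O\subset B_2$ and numbers $s>0$, $\gamma\in(0,1)$ such that
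$\beta_k(\cdot,s)\le\gamma$ on $O$ for large $k$.
\item[(ii)] $E$ lies in a hyperplane.
\item[(iii)] $\cH^{n-1}(E)<\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Inclusion of balls gives $f_k(y,s)\le f_k(z,s+d_k(y,z))$. Together with
\eqref{slope}, this shows that the $f_k$ are uniformly Lipschitz on compact
subsets of $B_2\times(0,\infty)$. Since $f_k(0,1)=0$, a subsequence converges
locally uniformly to a continuous function $f$. In the limit,
$f(y,s)-\log s$ is nonincreasing in $s$, and $f(y,s)\le f(z,s+|y-z|)$. Hence
\[
\ell=\lim_{s\to\infty}\big(f(y,s)-\log s\big)\in[-\infty,\infty)
\]
exists and does not depend on $y$. Define the compact set
\[
E=\{y\in\overline{B_1}\mid f(y,s)-\log s\text{ is independent of }s\}.
\]

\emph{Proof of} (i). If $y\in\overline{B_1}\setminus E$, there are $s<t$ and
$\gamma\in(0,1)$ with $f(y,t)-f(y,s)<\gamma\log(t/s)$. By \eqref{slope} and the
monotonicity of $\beta_k$,
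\[
\beta_k(z,s)\le\frac{f_k(z,t)-f_k(z,s)}{\log(t/s)}+o(1)
\]
uniformly in $z\in B_2$. The right side is less than $\gamma$ for $z$ in a fixed
neighborhood of $y$ and $k$ large. This proves (i).

For (ii) and (iii) we may assume $E\ne\emptyset$. Then $\ell$ is finite, and
replacing $U_k$ by $e^{-\ell N_k}U_k$ makes $\ell=0$. Now $f(y,s)\ge\log s$ for
all $y\in B_2$, with equality when $y\in E$. Consequently, for fixed $y,s,t$, a
fixed compact set $S\subset\R^n$, and all large $k$,
\begin{align}
\|U_k\|_{L^2(B_t(y))}&\ge s^{N_k}
&&\text{if }y\in B_2\text{ and }0<s<t,\label{lower}\\
\|U_k\|_{L^2(S)}&\le s^{N_k}
&&\text{if }\dist(\cdot,E)<s\text{ on }S.\label{upper}
\end{align}
Indeed, in the first case $B_t(y)$ contains $\BB^k_{s'}(y)$ for a fixed $s'>s$.
In the second, $S$ is covered by a fixed finite number of balls
$\BB^k_{s'}(y_i)$, with $y_i\in E$ and a fixed $s'<s$.

\emph{Proof of} (ii). Suppose that $E$ lies in no hyperplane. Then its convex
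hull contains a closed ball $\overline{B_\eta(y)}\subset\overline{B_1}$. For each
unit vector $e$ there is thus a point $a\in E$ with $(a-y)\cdot e\ge\eta$. Put
$R=4/\eta\ge4$. For $0\le t\le R$,
\[
|y+te-a|^2\le t^2-2\eta t+4\le R^2-4<(R-\eta/2)^2 .
\]
So \eqref{upper} gives $\|U_k\|_{L^2(B_R(y))}\le(R-\eta/2)^{N_k}$. This
contradicts \eqref{lower} with $s=R-\eta/4$ and $t=R$.

\emph{Proof of} (iii). Suppose that $\cH^{n-1}(E)\ge\sigma$. Since $E$ is a
closed subset of a hyperplane section of $\overline{B_1}$, after a rotation we
have $E=\overline{B_1}\cap\{y_n=0\}$. Fix $0<\epsilon<\frac1{30}$, and let
$\Sigma=\overline{B_1}\cap\{0\le y_n\le\epsilon\}$. On the closed
$\epsilon$-neighborhood of $\Sigma$ we have $\dist(\cdot,E)\le2\epsilon$. By
\eqref{upper} and \eqref{interior},
\[
\sup_\Sigma\big(|U_k|+|\nabla U_k|\big)\le C_\epsilon(3\epsilon)^{N_k}.
\]
Choose a smooth function $\chi=\chi(y_n)$ with values in $[0,1]$, equal to $0$
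for $y_n\le0$ and to $1$ for $y_n\ge\epsilon$. In $B_1$ its derivatives are
supported in $\Sigma$. Hence
$|\triangle_k(\chi U_k)|\le|\chi U_k|+(4\epsilon)^{N_k}$ in $B_1$ for large $k$.
We absorb the error by appending it as a constant component. The
$\R^{m+1}$-valued function
\[
V_k=\big(\chi U_k,\ (4\epsilon)^{N_k}\big)
\qquad\text{satisfies}\qquad
|\triangle_kV_k|\le2|V_k|\quad\text{in }B_1 .
\]
Let $p=-e_n/5$. For large $k$, the ball $\BB^k_{1/6}(p)$ lies in $\{y_n<0\}$. The
ball $\BB^k_{1/3}(p)$ contains $B_{1/30}(e_n/15)$, on which $\chi=1$. The closure
of $\BB^k_{2/3}(p)$ lies in $B_1$, on which $\dist(\cdot,E)\le1$. By
\eqref{lower} and \eqref{upper},
\begin{gather*}
\|V_k\|_{L^2(\BB^k_{1/6}(p))}\le C(4\epsilon)^{N_k},\qquad
\|V_k\|_{L^2(\BB^k_{1/3}(p))}\ge31^{-N_k},\\
\|V_k\|_{L^2(\BB^k_{2/3}(p))}\le C\,2^{N_k}.
\end{gather*}
Apply Corollary \ref{three} to $V_k$, in the normalized metric $g_k$ and with
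$K=2$. It gives $31^{-N_k}\le C(4\epsilon)^{\theta N_k}2^{N_k}$. Letting
$k\to\infty$, we find $(4\epsilon)^\theta\ge1/62$. Since $\theta$ depends only on
$n$, this fails for small $\epsilon$.
\end{proof}

\section{Nodal sets of bi-Laplace equations}

We first bound the nodal measure in a small ball by a power of the frequency.

\begin{proposition}\label{local}
There is an integer $k\ge4$, depending only on $n$ and $m$, with the following
property. If $U\not\equiv0$ satisfies \eqref{ineq} on a normalized manifold, then
for every $k$-admissible ball
\[
\cH^{n-1}\big(\{U=0\}\cap\BB_r(x)\big)\le k\,r^{n-1}\mathcal N_k(x,r)^k .
\]
\end{proposition}

\begin{proof}
Suppose that the estimate fails for each $k\ge4$, for some $\cM_k$, $K_k$ and
$U_k$. Let $\cH^{n-1}_\delta$ be the approximating Hausdorff measure, defined by
covers with sets of diameter at most $\delta$. It is monotone and subadditive,
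and it increases to $\cH^{n-1}$ as $\delta\downarrow0$. So for some $\delta_k>0$,
\[
Q_k=\sup\frac{\cH^{n-1}_{\delta_k}(Z_k\cap\BB_r(x))}
{r^{n-1}\mathcal N_k(x,r)^k}>k,
\]
where the supremum is over the $k$-admissible balls of $\cM_k$. A ball of radius
$r\le1$ is covered by $C(1+1/\delta_k)^n$ sets of diameter at most
$\min\{r,\delta_k\}$. Since $\mathcal N_k\ge1$, it follows that $Q_k<\infty$.

Choose $\BB_{r_k}(x_k)$ whose quotient is at least $(1-1/k)Q_k$, and blow up
these balls as in Section 3. For $A\subset B_2$, regarded as a subset of $\cM_k$
with its original metric, put
\[
\mu_k(A)=\frac{\cH^{n-1}_{\delta_k}(Z_k\cap A)}{Q_k\,r_k^{n-1}N_k^k}.
\]
Then $\mu_k$ is monotone and subadditive, and
\begin{equation}\label{mass}
\mu_k(B_1)\ge1-1/k .
\end{equation}
If $s\le1$ and $\BB^k_{2s}(y)\subset B_2$, then $\BB^k_s(y)$ corresponds to a
$k$-admissible ball of radius $r_ks$. The definition of $Q_k$ and \eqref{slope}
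give
\begin{equation}\label{density}
\mu_k\big(\BB^k_s(y)\big)\le s^{n-1}\sup_{z\in\BB^k_{2s}(y)}\beta_k(z,ks)^k
\le s^{n-1}.
\end{equation}

Pass to a subsequence along which $N_k$ is bounded or tends to infinity, and then
to the subsequence and the set $E$ given by Lemma \ref{bounded} or
Lemma \ref{large}. We claim that
\begin{equation}\label{negligible}
\text{every point of $\overline{B_1}\setminus E$ has a neighborhood $O'$ with
$\mu_k(O')\to0$.}
\end{equation}
In the bounded case this follows from Lemma \ref{bounded}, because
$Q_kN_k^k>k$ and $\cH^{n-1}_\delta\le\cH^{n-1}$. In the other case, take $O$, $s$
and $\gamma$ from Lemma \ref{large}(i), and a ball $O'\Subset O$ around the
point. Cover $O'$ by $Ck^n$ balls $\BB^k_{s/k}(y)$ with $y\in O'$, where $C$ is
independent of $k$. For large $k$ their doubles lie in $O$, so \eqref{density}
gives $\mu_k(O')\le Ck^n\gamma^k\to0$. This proves \eqref{negligible}.

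In both cases $E$ is covered by finitely many balls $B_{s_i}(y_i)$, each meeting
$E$, with $s_i<\frac14$ and $\sum s_i^{n-1}<1$. This is clear if
$\cH^{n-1}(E)=0$. Otherwise $E$ lies in a hyperplane and $\cH^{n-1}(E)<\sigma$.
By Vitali's covering theorem, the Lebesgue measure of $E$ in that hyperplane is
the infimum of $\sigma\sum s_i^{n-1}$ over covers by arbitrarily small open
discs. By compactness, finitely many discs suffice.

Choose $t_i\in(s_i,\frac14)$ with $\sum t_i^{n-1}<1$. For large $k$ we have
$B_{s_i}(y_i)\subset\BB^k_{t_i}(y_i)$ and $\BB^k_{2t_i}(y_i)\subset B_2$. The
compact set $\overline{B_1}\setminus\bigcup B_{s_i}(y_i)$ is covered by finitely
many of the neighborhoods in \eqref{negligible}. Therefore \eqref{mass} and
\eqref{density} give
\[
1-\frac1k\le\mu_k(B_1)\le\sum_it_i^{n-1}+o(1),
\]
which is impossible for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
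Take $k$ from Proposition \ref{local}, and cover $\cM$ by $Cr^{-n}$ balls of
radius $r=k^{-2}K^{-1/2}$. Since $kr\le\frac14$, Lemma \ref{global} gives
$\mathcal N_k(x,r)\le CK^2$ for each of them. Summing the local estimates, we
obtain
\[
\cH^{n-1}(\{U=0\})\le Cr^{-1}K^{2k}\le CK^{2k+\frac12}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By elliptic regularity, $u\in W^{4,p}(\cM)$ for all $p<\infty$. The function
$U=(u,M^{-1/2}\triangle u)$ satisfies
\[
|\triangle U|=\big|(\triangle u,\ M^{-1/2}Wu)\big|\le M^{1/2}|U|,
\]
and its zero set is $\{u=\triangle u=0\}$. Apply Theorem \ref{th2} with
$K=M^{1/2}$ and $m=2$, or with $m=4$ if $u$ is complex-valued. This gives the
result with $\alpha=k+\frac14$.
\end{proof}

\begin{remark}
With $m=1$ and $K=\max\{1,\lambda\}$, Theorem \ref{th2} gives the polynomial
bound of \cite{Lo} for eigenfunctions. If $\triangle^lu=Wu$ with $|W|\le M$, take
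$K=M^{1/l}$ and $U=(u,K^{-1}\triangle u,\dots,K^{1-l}\triangle^{l-1}u)$. This
gives a polynomial bound for the common zero set of
$u,\triangle u,\dots,\triangle^{l-1}u$. Because $k$ is found by compactness, the
proof provides no numerical value for the exponent.
\end{remark}

\end{document}
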